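\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\cH{\mathcal{H}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\ep{\varepsilon}
\def\su{\mathsf{u}}

\begin{document}

\title{Tracy--Widom Fluctuations for the Stochastic Heat Equation
with Multiplicative Noise Correlated in Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the law of the Skorohod solution of
$u_t=\frac12\Delta u+u\dot W$ when the Gaussian noise is correlated
in time. Our main result concerns a time-independent noise on
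$\bR^2$ (Hurst index $H=1$), either white or colored by a
short-range kernel. For every $39/28<\kappa<3/2$, the logarithm of
the fundamental solution at time $N$ and distance $N^{\kappa}$ has
GUE Tracy--Widom fluctuations of order $N^{1-2\kappa/3}$, and its
joint laws converge to those of the directed landscape. For white
noise, this answers a question of Quastel, Ram\'{\i}rez and Vir\'ag.
We prove the same for the heat kernel of $\frac12\Delta+V$, where $V$
is a smooth planar Gaussian potential. In dimension one, we obtain
the Tracy--Widom limit for a weak noise colored in time and space,
and for a fractional noise whose index tends to $1/2$. The proofs
reduce the problem to exponential moments of the difference of two
intersection local times.
\end{abstract}

\section{Introduction}

Consider the equation
\begin{equation}\label{heat}
\frac{\partial u}{\partial t}=\frac12\Delta u+u\dot W,
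\qquad t>0,\ x\in\bR^d,
\end{equation}
where $\dot W$ is a Gaussian noise with covariance
$\gamma(t-s)f(x-y)$ and the product is taken in the Skorohod (Wick)
sense. The fractional case $\gamma(t)=H(2H-1)|t|^{2H-2}$ was treated
by Hu and Nualart \cite{HN} for $f=\delta_0$, and by Balan and Tudor
\cite{BT} for colored kernels $f$. These authors gave conditions for
the existence of the solution, and wrote its moments in terms of a
weighted intersection local time of independent Brownian motions.
Their formula underlies much of the later work on existence and on
the growth of moments; see e.g. \cite{HHNT,Chen,CDOT}.

At large times the moments are carried by rare realizations of the
noise, and they do not identify the typical fluctuations of
$\log u$. These are known for the space-time white noise in dimension
one. In that case $\log u$ solves the KPZ equation, its fluctuations
follow the GUE Tracy--Widom law \cite{ACQ}, and its scaling limit is
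the directed landscape \cite{DOV,Wu}. The proofs use exact formulas,
which are not available once the noise is correlated in time.

The strongest correlation is $H=1$, when the noise does not depend on
time. In dimension $d=2$, the solution is then the partition function
of an {\em undirected} polymer in a planar environment. For white
noise this model is invariant under rotations, and its second moment
is finite only up to a critical time. Quastel, Ram\'{\i}rez and
Vir\'ag \cite{QRV} constructed the solution in $L^1(\Omega)$ for all
times. They proved that the solution started from $\delta_0$,
observed at time $tN$ and distance $tN^{3/2}$ and suitably
normalized, converges to the one-dimensional solution at time $t$.
The Tracy--Widom law appears after a second limit $t\to\infty$. They
conjectured that, for some $\kappa_c<3/2$, it appears in the single
limit of time $N$ and distance $N^\kappa$, exactly when
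$\kappa_c<\kappa<3/2$. They also asked for {\em any} value of
$\kappa$ for which this can be proved.

In this article we prove it for all $39/28<\kappa<3/2$. In this range,
\begin{equation}\label{intro1}
\log u\big(N,(N^\kappa,0)\big)=-\frac12N^{2\kappa-1}
-\frac1{24}N^{3-2\kappa}+2^{-1/3}N^{1-2\kappa/3}\chi_N,
\end{equation}
where $\chi_N$ converges in law to a GUE Tracy--Widom variable. When
the endpoints vary on the transversal scale $N^{1-\kappa/3}$, the
joint laws converge to those of the directed landscape. The result
holds for white noise, and also for the Bessel, heat and Poisson
kernels of \cite{BT}. The model is fixed, and only the observation
point moves. To our knowledge, this is the first Tracy--Widom limit
for a rotation invariant polymer along an explicit single scaling.

We also treat the classical parabolic Anderson model, in which the
product is the ordinary one. If $V$ is a stationary Gaussian field on
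$\bR^2$ whose covariance $f\ge0$ is smooth and compactly supported,
with integral one, then (\ref{intro1}) holds for the heat kernel of
$\frac12\Delta+V$, with two more explicit terms in the centering.
(See \cite{KPvZ} for the leading order of the planar model with white
potential at large times.) Finally, we obtain the Tracy--Widom limit
in dimension one for two families of noises correlated in time, one
of which is the fractional noise with $H$ close to $1/2$.

Tracy--Widom limits for {\em directed} models with independent weights
have been obtained by comparison with a solvable model, near an axis
in \cite{BS,BM} and at weak disorder in \cite{KQ,Ransford}. In our
setting the paths can turn back, and there are no independent weights
to exchange one at a time. We compare the covariances on path space
instead, using Kahane's interpolation \cite{Kahane}. The error is a
quenched average of the difference between two intersection local
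times. We bound it by an exponential moment under two independent
Brownian bridges. This step is a variant of the quadratic replica
coupling of Guerra and Toninelli \cite{GT}, which was applied to
polymers by Lacoin \cite{Lacoin} (see also \cite{CRW}). As in
\cite{QRV}, a small set of paths has to be removed first, since the
exponential moments are otherwise infinite.

The article has the following plan. Section 2 introduces the model
and recalls the results that we use. Section 3 contains the
comparison inequality. In Section 4 we estimate the intersection
local times. The limit theorems are proved in Section 5. Some bounds
on a Green function are left to Appendix A.

\section{Preliminaries}

We treat all cases through one planar model. Points of $\bR^2$ are
written $z=(y,x)$, and we call $y$ the longitudinal coordinate and
$x$ the transversal one. We denote by $p_t$ the heat kernel of
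$\frac12\Delta$, in dimension one or two.

Let $\Gamma$ be a symmetric, non-negative definite, non-negative
tempered measure on $\bR^2$, which is finite on each strip
$\{|y|\le a\}$. Let $W$ be an isonormal Gaussian process on the
completion $\cH$ of the real Schwartz functions for the inner product
$\langle\varphi,\psi\rangle_\cH=\int\varphi\,(\Gamma*\psi)\,dz$. Let
$\ep\ge0$. {\em We assume throughout that $\ep=0$ or
$\Gamma(\bR^2)\le1$.}

For $e=(s,x;t,x')$ with $s<t$, let $\bP_e$ be the law of two
independent Brownian bridges on $[s,t]$: a bridge $w$ from $0$ to
$0$, and a bridge $b$ from $x$ to $x'$. We set
$$X_r=(r+\ep w_r,\,b_r),\qquad \bar X_r=(r,\,b_r),\qquad r\in[s,t].$$
The occupation measures of these paths are $o_X$ and $\bar o_X$, and
$o_X^z$ is the translate of $o_X$ by $z$. Bold symbols $\bP,\bE$
refer to the paths.

\begin{definition}\label{defZ}
The {\bf partition function} $Z_e$ is the integrable,
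$\sigma(W)$-measurable random variable such that, for any real
Schwartz function $\varphi$,
\begin{equation}\label{Stransform}
E\big[Z_e\,e^{iW(\varphi)+\|\varphi\|_\cH^2/2}\big]
=\bE_e\exp\Big(i\int_s^t(\Gamma*\varphi)(X_r)\,dr\Big).
\end{equation}
\end{definition}

Relation (\ref{Stransform}) determines $Z_e$. It says that $Z_e$ is
the density of the law of the noise shifted by $\Gamma*o_X$, so that
$Z_e\ge0$ and $EZ_e=1$ (see \cite{Shamov}). By the Feynman--Kac
formula, it is also the mild Skorohod equation tested against
$e^{iW(\varphi)}$, in each of the following two situations.

\begin{example}\label{ex1}
{\rm Let $\ep=0$, and regard $y$ as time. Then $p_{t-s}(x'-x)Z_e$ is
the fundamental solution of (\ref{heat}) in dimension one, for the
noise with covariance $\Gamma$. The fractional-colored noise
corresponds to $\Gamma=H(2H-1)|y|^{2H-2}dy\otimes f$. The space-time
white noise corresponds to $\Gamma=\delta_0$, and in this case we
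write $\bar Z_e$ instead of $Z_e$.}
\end{example}

\begin{example}\label{ex2}
{\rm Let $d=2$, and let the noise be time-independent, its covariance
$f$ being a probability measure. Let $u(t;a,a')$ be the solution of
(\ref{heat}) started from $\delta_a$ and evaluated at $(t,a')$. Fix
$v>0$. Take $\ep=v^{-2}$, and let $\Gamma$ be the image of $f$ under
$(z_1,z_2)\mapsto(v^{-3}z_1,v^{-1}z_2)$. By Brownian scaling, for a
rescaled noise $W$ which does not depend on $e$,
\begin{equation}\label{scaling}
u\big(v^2(t-s);a,a'\big)=p_{v^2(t-s)}(a'-a)\,Z_e,
\quad a=(v^3s,vx),\ a'=(v^3t,vx').
\end{equation}
Here $v$ is the longitudinal speed of the polymer.}
\end{example}

We need a few facts about Brownian paths. A {\em free motion} is a
process
$$Y_u=\zeta+(\pm u+\ep'\beta^1_u,\ \beta^2_u),\qquad u\ge0,$$
where $\zeta\in\bR^2$, $\ep'\in\{0,\ep\}$, and $\beta^1,\beta^2$ are
independent Brownian motions. For $V\ge0$ we put
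$k_\theta(V)=\sup_YE\int_0^\theta V(Y_u)du$, the supremum being over
all free motions. Khasminskii's lemma (\cite{Simon}, Lemma B.1.2),
which holds for any Markov process, states that for $\theta\le\infty$,
\begin{equation}\label{khas}
k_\theta(V)<1\quad\Longrightarrow\quad
E\exp\int_0^\theta V(Y_u)du\le\frac1{1-k_\theta(V)}.
\end{equation}

The first half of a one-dimensional bridge from $x$ to $x'$ of
duration $\tau$ has density at most $\sqrt2\,e^{(x'-x)^2/(2\tau)}$
with respect to Brownian motion. The same is true of the second half,
run backwards. By the Cauchy--Schwarz inequality, for any bounded
continuous $V$,
\begin{equation}\label{halves}
\bE_e\exp\int_s^tV(X_r)dr\le 2e^{\frac{(x'-x)^2}{2(t-s)}}
\sup_YE\exp\Big(2\int_0^{(t-s)/2}V(Y_u)du\Big).
\end{equation}
With (\ref{khas}) and the Markov property, this shows that if $V\ge0$
and $k_\theta(V)\le1/(4c)$, then
\begin{equation}\label{expbound}
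\bE_e\exp\Big(c\int_s^tV(X_r)dr\Big)\le
4\,e^{\frac{(x'-x)^2}{2(t-s)}}\,2^{(t-s)/\theta}.
\end{equation}
Both inequalities also hold with $\bar X$ in place of $X$.

Let $\varrho$ be a smooth symmetric probability density supported in
the disc of radius $1/2$, and let $q=\varrho*\varrho$. The
transversal coordinate of $Y_u$ has density at most
$(2\pi u)^{-1/2}$, and is independent of the longitudinal one.
Integrating first over the longitudinal coordinate of $\bar X$, we
get, for every path $X$,
\begin{equation}\label{kato}
k_\theta(q*\bar o_X)\le\int_0^\theta(2\pi u)^{-1/2}du\le\sqrt\theta .
\end{equation}

For two paths $X,X'$ we define the (mollified) intersection local
times
$$L_z=\iint q(X_r+z-X'_{r'})\,drdr',\qquad
\bar L=\iint q(\bar X_r-\bar X'_{r'})\,drdr',$$
and the convoluted intersection local time $L=\int L_z\,\Gamma(dz)$.
Then $L$ is the covariance of the Gaussian field
$X\mapsto W(\varrho*o_X)$, and $\bar L$ is the corresponding
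covariance in the white directed model. Both are non-negative and
bounded. Set
$$Z_e^\varrho=\bE_e\exp\Big(W(\varrho*o_X)-\frac12L(X,X)\Big),$$
and let $\bar Z_e^\varrho$ be its analogue for $\ep=0$,
$\Gamma=\delta_0$.

\begin{lemma}\label{approx}
$Z_e$ exists, and $Z_e^\varrho\to Z_e$ in $L^1(\Omega)$ as the
support of $\varrho$ shrinks to $0$.
\end{lemma}

\noindent{\bf Proof:} Let $\ep=0$. Only a strip, of finite
$\Gamma$-mass $M$, contributes to $L$. By Jensen's inequality,
$E(Z_e^\varrho)^2=\bE_e^{\otimes2}e^L\le\sup_z\bE_e^{\otimes2}e^{ML_z}$.
This is bounded uniformly in $\varrho$, by (\ref{expbound}) and
(\ref{kato}). Any weak limit of $Z_e^\varrho$ in $L^2(\Omega)$
satisfies (\ref{Stransform}).

Let $\ep>0$. For $\Gamma=\delta_0$, the existence is given by
Theorems 1 and 2 of \cite{QRV}: the law of the planar white noise
$\xi$, shifted by the occupation measure of an independent Brownian
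bridge, is absolutely continuous with respect to the law of $\xi$. If
$\Gamma(\bR^2)\le1$, then $0\le\widehat\Gamma\le1$. We can thus write
$W=\Gamma*\xi+W'$, with $W'$ independent of $\xi$ and of spectral
density $\widehat\Gamma-\widehat\Gamma^2$. The conditional
expectation given $W$ of the white-noise partition function satisfies
(\ref{Stransform}).

The maps $\varphi\mapsto\varrho*\varphi$ are self-adjoint
contractions of $\cH$ which converge strongly to the identity. Their
second quantizations $P_\varrho$ are contractions of $L^1(\Omega)$
which converge strongly to the identity (\cite{Janson}, Chapter 4).
Testing against $e^{iW(\varphi)}$ gives $P_\varrho Z_e=Z_e^\varrho$.
$\Box$

\vspace{3mm}

For $\su=(x,s;x',t)$ with $s<t$, and $T>0$, let
$$e_T(\su)=(Ts,\,2^{1/3}T^{2/3}x;\ Tt,\,2^{1/3}T^{2/3}x'),$$
$$\cL_T(\su)=\Big(\frac2T\Big)^{1/3}\Big(\log Z_{e_T(\su)}
+\frac{(t-s)T}{24}\Big)-\frac{(x'-x)^2}{t-s}.$$
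We define $\bar\cL_T$ in the same way from $\bar Z$. We use the
following two results on the KPZ equation. The first is due to Amir,
Corwin and Quastel \cite{ACQ} and the second to Wu \cite{Wu}.

\begin{theorem}\label{known}
As $T\to\infty$: (i) $\bar\cL_T(0,0;0,1)$ converges in law to a GUE
Tracy--Widom variable $\chi$; (ii) the finite-dimensional
distributions of $\bar\cL_T$ converge to those of the directed
landscape $\cL$ of \cite{DOV}.
\end{theorem}

Our one-point statements use only part (i).

\section{Comparison of two partition functions}

In this section $\mu_1,\ldots,\mu_n$ are probability measures on a
measurable space. Let $K$ be the bounded, non-negative covariance of
a measurable centered Gaussian field $F$ on this space. We put
$$M_i(d\sigma)=e^{F(\sigma)-K(\sigma,\sigma)/2}\mu_i(d\sigma),$$
and we denote by $Z_i(K)$ the total mass of $M_i$. We write
$\langle\cdot\rangle_{ij}$ for the average under
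$M_i\otimes M_j/(Z_iZ_j)$.

We use Kahane's interpolation formula \cite{Kahane}, which follows
from Gaussian integration by parts. If
$K_\theta=(1-\theta)K_0+\theta K_1$, and $\Phi$ has bounded
derivatives of orders one and two, then
\begin{equation}\label{interp}
\frac{d}{d\theta}E\,\Phi\big((\log Z_i(K_\theta))_i\big)
=\frac12\sum_{i,j}E\big[(\partial_{ij}\Phi-\delta_{ij}\partial_i\Phi)
\langle K_1-K_0\rangle_{ij}\big].
\end{equation}
For bounded $J$, two applications of Jensen's inequality give
\begin{equation}\label{jensen}
E\langle J\rangle_{ij}\le E\log\langle e^J\rangle_{ij}
\le\log\iint e^{K+J}d\mu_id\mu_j-E\log Z_i-E\log Z_j .
\end{equation}

The first lemma is the replica coupling bound of \cite{GT,Lacoin}.

\begin{lemma}\label{lower}
If $\iint e^{2K}d\mu_id\mu_i\le e^B$, then $E\log Z_i(K)\ge-B$, and
$P(Z_i(K)<e^{-a})\le(B+1)/a$ for all $a>0$.
\end{lemma}

\noindent{\bf Proof:} Let $g(\theta)=-E\log Z_i(\theta K)$ for
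$\theta\in[0,1]$. By (\ref{interp}), and (\ref{jensen}) with $J=K$,
we have $g'=\frac12E\langle K\rangle_{ii}\le B/2+g$. Since $g(0)=0$,
it follows that $g(1)\le(e-1)B/2\le B$. As
$E(\log Z_i)^+\le EZ_i=1$, the last claim is Markov's inequality.
$\Box$

\begin{proposition}\label{compare}
Let $K_0,K_1$ be as above. Suppose that for some $m,B>0$ and all
$i,j$, the integrals of $e^{2K_0}$, $e^{2K_1}$ and $e^{|K_1-K_0|/m}$
with respect to $\mu_i\otimes\mu_j$ are at most $e^B$. Then
\begin{align*}
\big|E\Phi\big((\log Z_i(K_1))_i\big)&-E\Phi\big((\log Z_i(K_0))_i\big)\big|\\
&\le3mB\Big(\sum_i\|\partial_i\Phi\|_\infty
+\sum_{i,j}\|\partial_{ij}\Phi\|_\infty\Big).
\end{align*}
\end{proposition}

\noindent{\bf Proof:} By H\"older's inequality,
$\iint e^{2K_\theta}d\mu_id\mu_j\le e^B$ for $\theta\in[0,1]$. Hence
$E\log Z_i(K_\theta)\ge-B$, by Lemma \ref{lower}. Take
$J=|K_1-K_0|/(2m)$. By the Cauchy--Schwarz inequality,
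$\iint e^{K_\theta+J}d\mu_id\mu_j\le e^B$. So (\ref{jensen}) yields
$E\langle|K_1-K_0|\rangle_{ij}\le6mB$. We conclude by
(\ref{interp}). $\Box$

\vspace{3mm}

In our application $B$ is of order $T$, and the fluctuations are of
order $T^{1/3}$. We therefore need $m=o(T^{-2/3})$.

\section{Estimates for the intersection local time}

We fix $\su_1,\ldots,\su_n$ and write $e_i=e_T(\su_i)$. The constants
$c,C>0$ may depend on the points $\su_i$, but not on $T$, $\ep$,
$\Gamma$ or $\varrho$. We assume that $T$ is large and that
$\ep T^{7/2}\le1$. For $e=e_i$, the duration $t-s$ is of order $T$,
and $(x'-x)^2/(t-s)\le CT^{1/3}$. We set
$$h=\ep T\log T+T^{-4}.$$

The first lemma shows that a bridge rarely works against a strong
drift. For $a>0$, let
$D_a(w)=\sup_{r,r'}\big(|w_r-w_{r'}|-a|r-r'|\big)$.

\begin{lemma}\label{stall}
If $w$ is a Brownian bridge from $0$ to $0$ of duration $\tau$, then
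$\bP(D_a(w)>x)\le C(1+a^2\tau)e^{-ax/2}$ for all $x>0$.
\end{lemma}

\noindent{\bf Proof:} Let $\beta$ be a Brownian motion,
$r_j=j/a^2$, and
$\xi_j=\sup_{r\ge r_j}(|\beta_r-\beta_{r_j}|-a(r-r_j))$. Then
$P(\xi_j>x)\le2e^{-2ax}$. If $r_j\le r<r_{j+1}$ and $r\le r'$, then
$|\beta_{r'}-\beta_r|-a(r'-r)\le2\xi_j+2/a$. A union bound gives
$P(D_a(\beta|_{[0,\tau/2]})>x/2)\le C(1+a^2\tau)e^{-ax/2}$. It remains
to note that $D_a(w)$ is at most the sum of its values on the two
halves of $w$, and that each half has density at most $\sqrt2$ with
respect to Brownian motion. $\Box$

\vspace{3mm}

Let $\phi_r=r+\ep w_r$. We denote by $G_e$ the event that
\begin{equation}\label{good}
\sup_r\ep|w_r|\le h\quad\mbox{and}\quad
\sup_{y\in\bR}\int_s^t\frac{1_{\{|\phi_r-y|\le3h\}}}{|\phi_r-y|^{1/2}}\,dr
\le C_1\sqrt h .
\end{equation}
Note that $G_e$ depends only on $w$.

\begin{lemma}\label{goodset}
If $C_1$ is a large constant, then
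$\bP_{e_i}(G_{e_i}^c)\le e^{-cT\log^2T}$.
\end{lemma}

\noindent{\bf Proof:} We may assume that $\ep>0$. The first condition
fails with probability at most $2\exp(-2T^2\log^2T/(t-s))$. For the
second, let $\rho=h/T^3$, so that $\rho\ge T^{-7}$ and
$\rho/\ep^2\ge T^{3/2}$. Let $\mathrm{occ}(I)$ be the time spent by
$\phi$ in an interval $I$.

By Lemma \ref{stall} with $a=1/(2\ep)$ and $x=\rho/\ep$, outside an
event of probability $e^{-cT^{3/2}}$ we have
$|\phi_r-\phi_{r'}|\ge\frac12|r-r'|-\rho$ for all $r,r'$. Then
$\mathrm{occ}(I)\le4|I|$ whenever $|I|\ge\rho$. The region
$\rho<|\phi_r-y|\le3h$ thus contributes at most $C\sqrt h$ to the
integral.

From any starting point, the process $\pm u+\ep\beta_u$ spends in $I$
an expected total time at most $|I|$. By (\ref{khas}), applied to the
two halves of the bridge,
$\bP_e(\mathrm{occ}(I)>4x|I|)\le6e^{-x}$. We use this with
$x=T^{3/2}+k$ for the intervals
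$I=[j\rho2^{-k},(j+1)\rho2^{-k}]$, $k\ge0$, which meet $[s-h,t+h]$.
There are at most $CT^82^k$ of them for each $k$. Outside an event of
probability $e^{-cT^{3/2}}$, they all satisfy
$\mathrm{occ}(I)\le4(T^{3/2}+k)|I|$. The region $|\phi_r-y|\le\rho$
then contributes at most
$$C\sum_{k\ge0}(T^{3/2}+k)(\rho2^{-k})^{1/2}\le CT^{3/2}\sqrt\rho
=C\sqrt h.\qquad\Box$$

For a continuous function $V$ with compact support, let
$$\|V\|_*=\sup_Y\Big|E\int_0^\infty V(Y_u)\,du\Big|,$$
the supremum being over all free motions. The next lemma shows that
$o_X$ and $\bar o_X$ are close in this norm. It requires no
regularity of the transversal path $b$.

\begin{lemma}\label{potential}
There is a constant $C_2$ such that, on $G_{e_i}$ and for all
$z=(y_0,x_0)$,
$$\|q*(o_X^z-\bar o_X)\|_*\le\eta(z)
:=C_2\,(h+|y_0|+x_0^2)^{1/2}\log T .$$
\end{lemma}

\noindent{\bf Proof:} Let $g$ be the Green function of a free motion
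started from $0$. By Appendix A, for $y\neq0$,
\begin{equation}\label{green}
g(y,x)\le C|y|^{-1/2},\quad |\partial_yg(y,x)|\le C|y|^{-3/2},\quad
|\partial_xg(y,x)|\le C|y|^{-1}.
\end{equation}
Since $q$ is a probability density, it is enough to bound
$$\int_s^t\big|g(X_r+z-\zeta)-g(\bar X_r-\zeta)\big|\,dr$$
uniformly in $\zeta=(y,x)$. Let $\ell=h+|y_0|+x_0^2$.

If $|r-y|\ge2\ell$, then along the segment joining the two arguments
of $g$, the first coordinate has modulus at least $|r-y|/2$. The
integrand is therefore at most
$C\ell|r-y|^{-3/2}+C\sqrt\ell\,|r-y|^{-1}$. Since $\ell\ge T^{-4}$
and $t-s\le CT$, this region contributes at most $C\sqrt\ell\log T$.

If $|r-y|<2\ell$, we bound the two terms separately. The second one
contributes at most $C\sqrt\ell$. The first one is at most
$C|\phi_r-y'|^{-1/2}$, where $y'=y-y_0$ satisfies $|r-y'|\le3\ell$.
The times with $|\phi_r-y'|\le3h$ contribute at most $C\sqrt h$, by
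(\ref{good}). At the other times,
$|\phi_r-y'|\ge\frac34|r-y'|$, and they contribute at most
$C\sqrt\ell$. $\Box$

\vspace{3mm}

A potential which is small in the norm $\|\cdot\|_*$ can be
multiplied by a large factor without changing the order of its
exponential moment.

\begin{lemma}\label{cancel}
Let $V,V^+$ be continuous with compact support, and $|V|\le V^+$.
Suppose that $\|V\|_*\le\eta\le2^{-8}$ and $k_\theta(V^+)\le2^{-8}$.
Then
$$\bE_{e_i}\exp\Big(\frac2{\sqrt\eta}\Big|\int_s^tV(X_r)dr\Big|\Big)
\le e^{C_\theta T},$$
where $C_\theta$ depends also on $\theta$. The same holds for
$\bar X$.
\end{lemma}

\noindent{\bf Proof:} Fix a free motion $Y$, and let $U(\zeta)$ be
the expectation of $\int_0^\infty V(Y_u)du$ when $Y_0=\zeta$. Put
$A_u=\int_0^uV(Y_r)dr$ and $A_u^+=\int_0^uV^+(Y_r)dr$. Then
$|U|\le\eta$, and $U(Y_u)+A_u$ is a continuous martingale. Let
$\lambda=8/\sqrt\eta$, so that $\lambda\eta\le1/2$. The process
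$$\big(1+\lambda U(Y_u)\big)\exp\big(\lambda A_u-2\lambda^2\eta A_u^+\big)$$
has drift
$$\lambda^2\big(UV-2\eta(1+\lambda U)V^+\big)(Y_u)\,
e^{\lambda A_u-2\lambda^2\eta A_u^+}\le0,$$
because $1+\lambda U\ge1/2$. It is thus a positive supermartingale,
and $E\exp(\lambda A_u-128A_u^+)\le3$. By the Cauchy--Schwarz
inequality and (\ref{khas}),
$$Ee^{4A_u/\sqrt\eta}\le\sqrt3\,\big(Ee^{128A_u^+}\big)^{1/2}
\le3\cdot2^{u/\theta}.$$
The same holds for $-V$. We conclude by (\ref{halves}). $\Box$

\vspace{3mm}

We now measure the distance between the model $(\ep,\Gamma)$ and the
white directed model. With $S_T=\{|y|\le T^2\}$, let
\begin{equation}\label{defm}
m_T=(\ep T)^{1/4}+|\Gamma(S_T)-1|
+\int_{S_T}\min\big(1,|y|^{1/4}+|x|^{1/2}\big)\,\Gamma(dy,dx).
\end{equation}
Let $\mu_i=\bP_{e_i}(\,\cdot\mid G_{e_i})$.

\begin{proposition}\label{key}
Suppose that $m_T\le1$. There is $m\le C(m_T+T^{-1})\log T$ such
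that, for all $i,j$, the integrals of $e^{2L}$, $e^{2\bar L}$ and
$e^{|L-\bar L|/m}$ with respect to $\mu_i\otimes\mu_j$ are at most
$e^{CT}$.
\end{proposition}

\noindent{\bf Proof:} We write $\bE^*$ for the integral with respect
to $\mu_i\otimes\mu_j$. When we fix one path and integrate over the
other, we drop the conditioning of the latter. This costs a factor
$2$ at most.

By the Markov property, $k_\theta$ changes by at most $2\|V\|_*$ when
$V$ is added to its argument. Also, $k_\theta$ is invariant under
translations. Hence (\ref{kato}) and Lemma \ref{potential} give, on
$G_{e_i}$ and for all $z$,
\begin{equation}\label{kato2}
k_\theta(q*o_X^z)\le\sqrt\theta+2\eta(0).
\end{equation}
Here $\eta(0)\le C T^{-1}$. Since
$L_z=\int(q*o_X^z)(X'_r)dr$, and similarly for $\bar L$, it follows
from (\ref{expbound}) that
\begin{equation}\label{crude}
\bE^*e^{32L_z}\le e^{CT},\qquad \bE^*e^{32\bar L}\le e^{CT},
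\end{equation}
uniformly in $z$.

Let $\sigma(z)=\min(1,\sqrt{\eta(z)})$. We claim that, uniformly in
$z$,
\begin{equation}\label{fine}
\bE^*\exp\big(|L_z-\bar L|/\sigma(z)\big)\le e^{CT}.
\end{equation}
If $\eta(z)>2^{-8}$, then $\sigma(z)\ge1/16$, and this follows from
(\ref{crude}). Otherwise we use the decomposition
$$L_z-\bar L=\int\big(q*(o_X^z-\bar o_X)\big)(X'_r)\,dr
+\int\big(q*(o_{X'}-\bar o_{X'})\big)(\bar X_r)\,dr .$$
For the first term we fix $X$, and apply Lemma \ref{cancel} to the
path $X'$, with $\eta=\eta(z)$ and $V^+=q*(o_X^z+\bar o_X)$. Its
hypotheses hold for a small constant $\theta$, by Lemma
\ref{potential}, (\ref{kato}) and (\ref{kato2}). For the second term
we fix $X'$, and apply the lemma to $\bar X$ in the same way, using
$\eta(0)\le\eta(z)$. The Cauchy--Schwarz inequality then gives
(\ref{fine}).

Under $\mu_i\otimes\mu_j$ the longitudinal coordinates are $O(T)$, so
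$L_z=0$ for $z\notin S_T$. As $\Gamma(S_T)\le2$, Jensen's inequality
and (\ref{crude}) give the bounds for $e^{2L}$ and $e^{2\bar L}$.
Moreover,
$$|L-\bar L|\le\int_{S_T}\frac{|L_z-\bar L|}{\sigma(z)}\,
\sigma(z)\Gamma(dz)+|\Gamma(S_T)-1|\,\bar L .$$
Let $m=\int_{S_T}\sigma\,d\Gamma+|\Gamma(S_T)-1|$. After division by
$m$, the right-hand side is an average, so the third bound follows
from Jensen's inequality, (\ref{crude}) and (\ref{fine}). Finally,
$$\sigma(y,x)\le C\big((\ep T)^{1/4}+T^{-1}
+\min(1,|y|^{1/4}+|x|^{1/2})\big)\log T,$$
which gives the bound on $m$. $\Box$

\section{Fluctuations of the solution}

We begin with a general criterion, in which $\ep$ and $\Gamma$ may
depend on $T$.

\begin{theorem}\label{general}
If $m_T\,T^{2/3}\log T\to0$ as $T\to\infty$, then $\cL_T(0,0;0,1)$
converges in law to $\chi$, and the finite-dimensional distributions
of $\cL_T$ converge to those of $\cL$.
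\end{theorem}

\noindent{\bf Proof:} The hypothesis implies $\ep T^{11/3}\to0$, so
Section 4 applies. By Lemma \ref{approx}, we can choose $\varrho$,
depending on $T$, such that
$$E|Z_{e_i}^\varrho-Z_{e_i}|+E|\bar Z_{e_i}^\varrho-\bar Z_{e_i}|
\le e^{-3T\log T},\qquad i\le n.$$
We apply Section 3 to the measures $\mu_i$, with $K_1=L$ and
$K_0=\bar L$. The event $G_{e_i}$ depends only on $w$, whereas
$\bar L$ depends only on the transversal paths. So we may take
$Z_i(\bar L)=\bar Z^\varrho_{e_i}$. We also have
$$Z^\varrho_{e_i}=\bP_{e_i}(G_{e_i})\,Z_i(L)+R_i,\qquad R_i\ge0,\quad
ER_i=\bP_{e_i}(G^c_{e_i})\le e^{-cT\log^2T}.$$
By Lemma \ref{lower} and Proposition \ref{key}, both $Z_i(L)$ and
$Z_i(\bar L)$ exceed $e^{-T\log T}$ with probability tending to one.
Markov's inequality then shows that
\begin{equation}\label{ratio}
Z_{e_i}/Z_i(L)\to1\quad\mbox{and}\quad
\bar Z_{e_i}/Z_i(\bar L)\to1\quad\mbox{in probability.}
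\end{equation}

Let $\Psi$ be a smooth function on $\bR^n$ with compact support. Let
$\Phi$ be its composition with the affine map which sends
$(\log Z_{e_i})_i$ to $(\cL_T(\su_i))_i$. The first and second
derivatives of $\Phi$ are $O(T^{-1/3})$. By Propositions
\ref{compare} and \ref{key}, together with (\ref{ratio}),
$$\big|E\Psi\big((\cL_T(\su_i))_i\big)-E\Psi\big((\bar\cL_T(\su_i))_i\big)\big|
\le C(m_T+T^{-1})\,T^{2/3}\log T+o(1).$$
This tends to zero, and we conclude by Theorem \ref{known}. $\Box$

\vspace{3mm}

We first apply the criterion in dimension one, with initial condition
$\delta_0$.

\begin{corollary}\label{oned}
(i) Let the noise be white in space and fractional in time, with index
$H=H_T>1/2$ such that $(2H-1)T^{2/3}\log^2T\to0$. Then
$(2/T)^{1/3}(\log u(T,0)+T/24)$ converges in law to $\chi$.

(ii) Let the noise have covariance $\beta^2\gamma\otimes f$, where
$\gamma$ and $f$ are probability measures with
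$\int|t|^{1/4}\gamma(dt)+\int|x|^{1/2}f(dx)<\infty$. Let
$\beta=N^{-a}$ with $2/11<a<1/4$, and $T=\beta^4N$. Then
$(2/T)^{1/3}(\log u(N,0)+T/24)$ converges in law to $\chi$.

In both cases $\cL_T$ converges to $\cL$ in finite-dimensional
distributions.
\end{corollary}

\noindent{\bf Proof:} We use Example \ref{ex1}. In case (i),
$\Gamma(S_T)=2HT^{4H-2}$, and a direct calculation gives
$m_T\le C(2H-1)\log T$. In case (ii), after rescaling time by
$\beta^4$ and space by $\beta^2$, the covariance $\Gamma$ is the image
of $\gamma\otimes f$ under $(t,x)\mapsto(\beta^4t,\beta^2x)$. Hence
$m_T\le C\beta$, and $\beta T^{2/3}=N^{(2-11a)/3}$. In both cases the
logarithm of the heat kernel is $O(\log T)$, and is negligible.
$\Box$

\vspace{3mm}

We come to the planar equation of Example \ref{ex2}. We define
$$a_N(s,x)=\big(N^\kappa s,\ 2^{1/3}N^{1-\kappa/3}x\big),\qquad
b_N=\frac12N^{2\kappa-1}+\frac1{24}N^{3-2\kappa}.$$
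The following theorem is our main result.

\begin{theorem}\label{main}
Let $39/28<\kappa<3/2$. Let the noise be time-independent on $\bR^2$,
and let its covariance $f$ be a probability measure with
$\int|z|^{1/2}f(dz)<\infty$ (for instance $f=\delta_0$).

(i) As $N\to\infty$, the field
\begin{equation}\label{field}
2^{1/3}N^{2\kappa/3-1}\Big[\log u\big(N(t-s);a_N(s,x),a_N(t,x')\big)
+(t-s)\,b_N\Big]
\end{equation}
converges in finite-dimensional distributions to the directed
landscape $\cL(x,s;x',t)$. In particular, (\ref{intro1}) holds.

(ii) Suppose that $f$ has a compactly supported density of class
$C^4$, and let $V$ be the continuous centered Gaussian field with
covariance $f$. Then (i) also holds when $u$ is replaced by the heat
kernel $u^V$ of $\frac12\Delta+V$, and $b_N$ is replaced by
$b_N-c_1N^{2-\kappa}-c_2N^{3-2\kappa}$, where
$$c_1=\int_0^\infty f(y,0)\,dy,\qquad
c_2=\frac12\int_0^\infty y\,\Delta f(y,0)\,dy .$$
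\end{theorem}

\noindent{\bf Proof:} Set $v=N^{\kappa-1}$ and
$T=N/v^2=N^{3-2\kappa}$. The condition $\kappa>39/28$ says that
\begin{equation}\label{range}
T^{11/3}/v^2=N^{13-28\kappa/3}\ \mbox{ is a negative power of }N.
\end{equation}
The first step proves (i), and the others prove (ii).

\vspace{2mm}

{\em Step 1.} We use Example \ref{ex2}, so that $\ep=v^{-2}$. The
last two terms of (\ref{defm}) are at most
$C(v^{-3/4}+v^{-1/2})\le C\ep^{1/4}$. Hence
$m_T\le C(\ep T)^{1/4}$, and the hypothesis of Theorem \ref{general}
follows from (\ref{range}). By (\ref{scaling}) and the formula for
the heat kernel, the field (\ref{field}) equals
$\cL_T(x,s;x',t)+O(T^{-1/3}\log N)$. This proves (i).

\vspace{2mm}

{\em Step 2.} We reduce (ii) to an estimate on the self-intersections.

Fix $(x,s;x',t)$, and let $N'=N(t-s)$. We return to the original
variables: $\bP$ is now the law of the planar bridge $B$ from
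$a_N(s,x)$ to $a_N(t,x')$ in time $N'$. Its mean velocity is
$(v,v')$, with $|v'|\le C/v$. Put
$$S=\frac12\int_0^{N'}\!\!\int_0^{N'}f(B_r-B_{r'})\,drdr',\qquad
M(dB)=e^{\int_0^{N'}V(B_r)dr-S}\,\bP(dB).$$
Then $EM=\bP$. After division by the heat kernel, $u$ is the total
mass $Z$ of $M$, and $u^V$ is $Z^V=\int e^SdM$. By (i),
$Z\ge e^{-T\log T}$ with probability tending to one.

Let $w$ be the first coordinate of $B$ minus its mean, and
$D=D_{v/2}(w)$. Let $f$ be supported in the disc of radius $R$. On
$\{D\le l\}$, only times with
\begin{equation}\label{window}
|r-r'|\le2(l+R)/v
\end{equation}
contribute to $S$ or to its derivative. By Lemma \ref{stall},
\begin{equation}\label{tail}
\bP(D>l)\le CNv^2e^{-vl/4}.
\end{equation}
Let $\alpha\ge0$ be a median of $S$, and
$A=\{D\le1,\ |S-\alpha|\le1\}$. We will prove that
\begin{equation}\label{goal}
\bP(A^c)\le e^{-cv},\qquad
P\Big(\int_{A^c}e^{S-\alpha}dM>e^{-cv}\Big)\to0 .
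\end{equation}
By (\ref{range}), $v\ge T^{11/6}$, so $e^{-cv}$ is negligible in
comparison with $e^{-T\log T}$. Thus (\ref{goal}) implies that, with
probability tending to one,
\begin{equation}\label{close}
|\log Z^V-\alpha-\log Z|\le2 .
\end{equation}
It also implies that $|\alpha-\bE S|\le2$, since $0\le S\le CN^2$.
We split $A^c$ according to the levels $l_1=vT\log^2N$ and
$l_2=T\log N$.

\vspace{2mm}

{\em Step 3.} The paths with $D>l_1$.

By the Gaussian tail bound for $\sup|V|$ on unit squares and the
Borel--Cantelli lemma, $|V(z)|\le\Theta\log(2+|z|)$ for all $z$, with
$\Theta<\infty$ a.s. Hence
$$\bE\,e^{2\int V(B_r)dr}\le\bE(2+\sup_r|B_r|)^{2\Theta N'}
\le e^{C_\Theta N\log N}.$$
Since $vl_1=N\log^2N$, the Cauchy--Schwarz inequality and
(\ref{tail}) show that, almost surely,
$\int_{\{D>l_1\}}e^SdM\le e^{-N}$ for all large $N$.

\vspace{2mm}

{\em Step 4.} The paths with $l_2<D\le l_1$. We claim that
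\begin{equation}\label{step4}
\bE\big[e^{2S};\,D\le l_1\big]\le e^{CN/v}.
\end{equation}

Let $\tau=2(l_1+R)/v=O(T\log^2N)$, so that $\tau=o(v)$ and
$\tau=o(N)$. By (\ref{window}), a contributing pair of times lies in
the first two thirds or in the last two thirds of $[0,N']$. On each
of these intervals (the second one reversed), $w$ has density at most
$\sqrt3$ with respect to Brownian motion. Let $\phi$ be a Brownian
motion with drift $v$, and
$J_r=\int_r^{r+\tau}1_{\{|\phi_{r'}-\phi_r|\le R\}}dr'$. By the
Cauchy--Schwarz inequality, it suffices to show that
$$E\exp\Big(c'\int_0^{N'}J_r\,dr\Big)\le e^{CN/v},
\qquad c'=4\|f\|_\infty .$$
The expected total time of $\phi$ in an interval of length $2R$ is at
most $2R/v$. So (\ref{khas}) gives
$Ee^{\lambda J_r}\le e^{4R\lambda/v}$ for $0\le\lambda\le v/(4R)$.
Let $I_j=\int_{j\tau}^{(j+1)\tau}J_rdr$. By Jensen's inequality,
$Ee^{2c'I_j}\le e^{C\tau/v}$. The $I_j$ with even $j$ are
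independent, and so are those with odd $j$. One more application of
the Cauchy--Schwarz inequality proves (\ref{step4}).

Since $vl_2=(N/v)\log N$, it follows from (\ref{tail}) and
(\ref{step4}) that
$$\bE\big[e^S;\,l_2<D\le l_1\big]\le e^{-N/v}\le e^{-v}.$$

{\em Step 5.} The paths with $D\le l_2$.

Let $l\ge1$. The set $\{D\le l\}$ is convex. Suppose that it contains
$B$ and $B+\psi$, where $\psi$ is a Cameron--Martin path. Applying
(\ref{window}) along the segment between them, we get
\begin{align*}
|S(B+\psi)-S(B)|&\le C\iint_{|r-r'|\le Cl/v}|\psi_r-\psi_{r'}|\,drdr'\\
&\le C\frac{l^2}{v^2}\int_0^{N'}|\dot\psi_r|\,dr
\le\Lambda_l\|\dot\psi\|_{L^2},
\end{align*}
where $\Lambda_l=Cl^2\sqrt T/v$. For large $N$, each of the sets
$\{D\le1,S\le\alpha\}$ and $\{D\le1,S\ge\alpha\}$ has probability at
least $1/3$. The Gaussian isoperimetric inequality \cite{Borell}
therefore gives
$$\bP\big(D\le l,\ |S-\alpha|>\Lambda_lr\big)\le Ce^{-r^2/4},\qquad
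\bE\big[e^{2|S-\alpha|};\,D\le l\big]\le Ce^{C\Lambda_l^2}.$$
For $1\le l\le l_2$ we have
$\Lambda_{2l}^2\le Cl\,T^4v^{-2}\log^3N=o(vl)$, by (\ref{range}).
With (\ref{tail}), this yields
$$\bE\big[e^{S-\alpha};\,l<D\le2l\big]\le e^{-cvl}.$$
We sum this over $l=1,2,4,\ldots$ up to $l_2$. Finally,
$\Lambda_1^{-2}\ge cv^2/T\ge cv$. So the event
$\{D\le1,|S-\alpha|>1\}$ has probability at most $e^{-cv}$, and the
expectation of $e^{S-\alpha}$ on it is also at most $e^{-cv}$.

This proves the first part of (\ref{goal}). The second part follows
from Steps 3--5 and Markov's inequality, because $EM=\bP$ and
$\alpha\ge0$.

\vspace{2mm}

{\em Step 6.} It remains to compute $\bE S$. If $\xi$ is a standard
normal vector in $\bR^2$, then
$$\bE S=\int_0^{N'}(N'-r)\,Ef\Big((vr,v'r)+\sqrt{r(1-r/N')}\,\xi\Big)dr .$$
The times $r\ge2R/v$ contribute $O(N^2e^{-cv})$. For $r\le2R/v$,
Taylor's formula shows that the expectation equals
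$f(vr,0)+\frac r2\Delta f(vr,0)+O(v^{-2})$. Hence
$$\bE S=N'\Big(\frac{c_1}v+\frac{c_2}{v^2}\Big)+O\Big(\frac N{v^3}\Big)
=(t-s)\big(c_1N^{2-\kappa}+c_2N^{3-2\kappa}\big)+o(1).$$
Part (ii) now follows from (\ref{close}) and part (i). $\Box$

\begin{remark}
{\rm Theorem \ref{main} shows that the threshold conjectured in
\cite{QRV}, if it exists, satisfies $\kappa_c\le39/28$. We do not
prove the full conjecture, since we say nothing about smaller values
of $\kappa$. We do not expect $39/28$ to be optimal: Lemma
\ref{cancel} loses a square root, and the paths $X$ and $\bar X$ are
coupled in the simplest possible way. Part (ii) does not cover a
white potential, whose self-intersection local time is not
concentrated in the sense of Step 5. Corollary \ref{oned} does not
cover a fixed index $H\in(1/2,1)$.}
\end{remark}

\appendix

\section{Bounds on the Green function}

We prove (\ref{green}). By reflection, we may assume that the drift
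is $+1$. If $\ep'=0$, then $g(y,x)=p_y(x)1_{\{y>0\}}$, and the bounds
are classical. If $\ep'>0$, then
$$g(y,x)=\int_0^\infty p_{\ep'^2u}(y-u)\,p_u(x)\,du
=\frac1{\ep'}\,g_1\Big(\frac y{\ep'^2},\frac x{\ep'}\Big),$$
where $g_1$ corresponds to $\ep'=1$. The three bounds are invariant
under this scaling, so it suffices to treat $g_1$.

Let $r=(x^2+y^2)^{1/2}$. By the integral representations of the
modified Bessel function of order zero,
$$g_1(y,x)=\frac1\pi e^{-(r-y)}k(r),\qquad
k(r)=\int_0^\infty\frac{e^{-ru}}{\sqrt{u(u+2)}}\,du .$$
Since $u(u+2)\ge\max(2u,u^2)$, we have $k(r)\le Cr^{-1/2}$ and
$|k'(r)|\le C\min(r^{-3/2},r^{-1})$. Moreover,
$$\partial_yg_1=\frac{e^{-(r-y)}}\pi\Big(\frac{r-y}r\,k+\frac yr\,k'\Big),
\qquad
\partial_xg_1=\frac{e^{-(r-y)}}\pi\,\frac xr\,(k'-k),$$
and $x^2\le2r(r-y)$. The functions $ae^{-a}$ and $\sqrt a\,e^{-a}$
are bounded for $a=r-y\ge0$. Therefore $g_1\le Cr^{-1/2}$,
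$|\partial_yg_1|\le Cr^{-3/2}$ and $|\partial_xg_1|\le Cr^{-1}$. The
bounds follow, since $r\ge|y|$.

\end{document}
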